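\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Which groups act generically on a stable theory?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coind}{Coind}
\DeclareMathOperator{\theo}{Th}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\DD}{\mathfrak{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
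\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
Let $T$ be a stable theory which eliminates quantifiers and imaginaries. Hoffmann asked for which $T$ and which groups $G$ the actions of $G$ on substructures of models of $T$ have a model companion. We characterize the groups for which this happens for at least one $T$. They are the groups of homological dimension at most one over every finite prime field, and the locally finite groups with bounded Frattini modules.

In particular, the only finitely presented examples are finite or free, whatever $T$ is. For a fixed $T$, the infinite finitely presented examples are exactly the non-trivial free groups of rank at most some $r(T)\in\{0,1,\ldots,\infty\}$, and every value of $r(T)$ occurs.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Galileo taught that the way a body falls does not depend on what the body is made of. This paper is about a principle of the same kind for group actions. The main reason why the generic action of a group may fail to be first-order axiomatizable does not depend on the structure on which the group acts.

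In \cite{Hof}, Hoffmann proposed to study actions of a fixed group $G$ on substructures of models of a stable theory $T$. This generalizes both generic automorphisms \cite{CP} and fields with a finite group action \cite{HK1}. Assuming that the model companion $T_G^{\mc}$ exists and has bounded models, he proved that it is simple and described its forking. The question he left open \cite[Question 2.9]{Hof} is for which pairs $(T,G)$ the model companion exists.

Earlier work fixes one member of the pair. For $G=\Zz$ there is the criterion of Baldwin and Shelah \cite{BS}. For one or two free generators and strongly minimal $T$, existence is equivalent to the definable multiplicity property \cite{KP,HH}. For finite $G$ it suffices that PAC is a first-order property in $T$ \cite{HK2}.

In the other direction, one fixes the theory of fields. Hrushovski excluded $\Zz^2$ (see \cite[Theorem 3.2]{Kik}). Beyarslan and Kowalski treated torsion abelian groups \cite{BK1} and finitely generated virtually free groups \cite{BK2}. Recently Yanagawa \cite[Theorem C]{Yan} settled this case in every characteristic: $G$ has to be locally free, or locally finite with the condition $\mathsf{B}(G)$ recalled below. Part of this is also stated in a preprint of Peng, see \cite[Section 1.2]{Yan}.

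These negative results use the algebra of fields, and one could expect simpler theories to allow many more groups. Indeed, actions on a pure set have a model companion for every $G$ \cite[Example 2.8]{Hof}. Kikyo asked about two commuting automorphisms in general, and left this open even under an extra hypothesis on algebraic closures (see \cite[Section 1.1]{Hof}). We show that in the setting of Hoffmann's main results, where $G$ acts on substructures and imaginaries are eliminated, no hypothesis on the stable theory is needed.

\subsection{Summary of results}
Throughout, a \emph{stable theory} is complete, has an infinite sort, and eliminates quantifiers and imaginaries. The last two conditions can always be arranged by passing to $T^{\eq}$ and naming the definable relations. We write $T_G^{\mc}$ for the model companion of the theory of $G$-actions on models of $T_{\forall}$.

Call $G$ \emph{flat} if $H_2(G,V)=0$ for every prime $p$ and every $\Fp[G]$-module $V$. Equivalently, the augmentation ideal of each $\Fp[G]$ is a flat module. Locally free groups are flat, and a finitely presented flat group is free.

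For a finite group $H$, let $\mathcal{K}_H$ be the kernel of its universal Frattini cover \cite[Chapter 22]{FJ}. Following \cite{Yan}, the condition $\mathsf{B}(G)$ says that for each prime $p$, the dimension of $\Hom_{\mathrm{cts}}(\mathcal{K}_H,\Fp)$ is bounded as $H$ ranges over the finite subgroups of $G$.

\begin{theorem}\label{mainA}
For a group $G$, the following are equivalent.
\begin{enumerate}
\item There is a stable theory $T$ such that $T_G^{\mc}$ exists.
\item $G$ is flat, or $G$ is locally finite and satisfies $\mathsf{B}(G)$.
\end{enumerate}
\end{theorem}

For example, no stable theory admits a generic action of a group containing $\Zz^2$ or $\mathrm{SL}_2(\Zz)$. The second theorem answers Hoffmann's question for a fixed theory.

\begin{theorem}\label{mainB}
For every stable theory $T$ there is $r(T)\in\{0,1,\ldots,\infty\}$ with the following properties.
\begin{enumerate}
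\item Let $G$ be infinite, and either finitely presented or finitely generated and linear. Then $T_G^{\mc}$ exists if and only if $G$ is free of rank at most $r(T)$.
\item If $T$ interprets an infinite field which is algebraically closed or has positive characteristic, then the same holds for all infinite finitely generated $G$.
\item If $r(T)=\infty$, then $T_G^{\mc}$ exists for all finite and all locally free groups $G$. If $\acl(\emptyset)=\dcl(\emptyset)$, then $r(T)\geqslant 2$ already implies $r(T)=\infty$.
\end{enumerate}
Every value of $r(T)$ is attained by an $\omega$-stable theory.
\end{theorem}

The obstruction in Theorem \ref{mainA} has two new ingredients. First, extensions of $G$ by compact modules can be realized as Galois extensions using only an indiscernible set and codes of finite sets (Proposition \ref{realize}). Second, if $G$ is not locally finite, any non-zero class in $H_2(G,V)$ can be made invisible in all finite modules while remaining non-zero (Lemma \ref{hide}). Together they replace the field-theoretic arguments.

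Several other ideas come from the case of fields. Proposition \ref{bounded} is the compactness argument of \cite{BK2}, and Lemma \ref{induce} is an argument of Hrushovski \cite[Proposition 2.2]{BK1}. The role of flat augmentation ideals, of pronilpotent Galois groups and of $\mathsf{B}(G)$ appears in \cite{Yan}. Subsection \ref{sub:fields} follows the strategy of \cite[Sections 8--9]{Yan}.

We do not know whether every flat group is locally free. This is the reason for the hypotheses in parts (1) and (2) of Theorem \ref{mainB}.

\section{Prelude}
\subsection{Preliminaries and conventions}
Let $T$ be a complete, possibly many-sorted, theory with quantifier elimination, in which every finite set of tuples has a code. We work in a sufficiently large monster model $\DD\models T$.

A \emph{$G$-structure} is a model of $T_\forall$ with an action $(\sigma_g)_{g\in G}$ by automorphisms. We view it inside $\DD$, so each $\sigma_g$ is a partial elementary map. An action by elementary maps on a set extends uniquely to its definable closure. The theory of $G$-structures is inductive. Hence $T_G^{\mc}$ exists exactly when the existentially closed (e.c.) $G$-structures form an elementary class.

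An e.c.\ $G$-structure $B$ has no proper $G$-extension inside $\acl(B)$, since in such an extension some algebraic formula would gain a solution. In particular $B=\dcl(B)$. For definably closed $B$ put $\gal(B)=\aut(\acl(B)/B)$. Closed subgroups of this profinite group correspond to definably closed sets between $B$ and $\acl(B)$ \cite{Po1}.

\begin{fact}\label{codes}
Fix $n$ and a finite tuple of sorts. There is a formula which, in every pair $(M,B)$ with $M\models T$ and $B=\dcl(B)\subseteq M$, says that the set of tuples $\{x_1,\ldots,x_n\}$ is $B$-definable.
\end{fact}

\begin{proof}
By compactness there are finitely many formulas $\theta_l(x,z_l)$ such that each such set equals $\theta_l(\DD,c)$ for some $l$ and a unique $c$. The set is $B$-definable if and only if it equals $\theta_l(\DD,c)$ for some $l$ and some $c$ in $B$.
\end{proof}

\begin{fact}\label{criterion}
Let $\mathcal{C}$ be a class of e.c.\ $G$-structures which is closed under ultraproducts. If every $G$-structure embeds into a member of $\mathcal{C}$, then $T_G^{\mc}$ exists.
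\end{fact}

\begin{proof}
Every model of $\theo(\mathcal{C})$ embeds elementarily into a member of $\mathcal{C}$, and an elementary substructure of an e.c.\ structure is e.c. So $\theo(\mathcal{C})$ is model complete, and it is the companion.
\end{proof}

\begin{lemma}\label{induce}
Let $T$ be stable, $H\leqslant G$, and let $B=\acl(B)$ be a $G$-structure. Every $H$-structure $C$ extending $B$ embeds over $B$, as an $H$-structure, into a $G$-structure extending $B$. In particular, if $B$ is e.c.\ as a $G$-structure, then it is e.c.\ as an $H$-structure.
\end{lemma}

\begin{proof}
Choose representatives $t_\lambda$ of the cosets $\lambda\in G/H$, with $t_H=1$. Choose $f_\lambda\in\aut(\DD)$ extending $\sigma_{t_\lambda}|_B$ so that the sets $f_\lambda(C)$ are independent over $B$. If $gt_\lambda=t_{g\lambda}h$ with $h\in H$, let $g$ map $f_\lambda(C)$ to $f_{g\lambda}(C)$ by $f_{g\lambda}\sigma_hf_\lambda^{-1}$. For fixed $g$ these maps are elementary and extend $\sigma_g|_B$. Types over $B$ are stationary, so their union is elementary. This defines an action of $G$, and $f_H$ is the required embedding.
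\end{proof}

\subsection{Profinite extensions and flat groups}
\begin{definition}
A \emph{profinite extension} of $G$ is an epimorphism $E\to G$ together with a profinite group topology on its kernel $N$ such that conjugation by each element of $E$ is continuous. A \emph{supplement} is a subgroup $E_0\leqslant E$ which maps onto $G$ and whose \emph{kernel} $E_0\cap N$ is closed.
\end{definition}

We use the ordinary homology and cohomology of the discrete group $G$, see \cite{Bro}. The elementary abelian pro-$p$ groups on which $G$ acts by continuous automorphisms are the duals $W^\vee=\Hom(W,\Fp)$ of $\Fp[G]$-modules $W$. There is a natural isomorphism
\begin{equation}\label{duality}
H^2(G,W^\vee)\cong\Hom(H_2(G,W),\Fp).
\end{equation}
Each $\omega\in H^2(G,W^\vee)$ defines a profinite extension. If it has a supplement with kernel $N_0$, then $N_0$ is a submodule and $\omega$ comes from $H^2(G,N_0)$.

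\begin{prop}\label{split}
A group $G$ is flat if and only if all its profinite extensions split.
\end{prop}

\begin{proof}
The implication from right to left follows from \eqref{duality}. Let $G$ be flat and let $E$ be a profinite extension. The fibres of $E\to G$ are compact, so the intersection of a chain of supplements is a supplement. Hence we may assume that $E$ has no proper supplement, and we must show that $N=1$.

Let $P$ be a Sylow subgroup of $N$. By the Frattini argument its normalizer in $E$ is a supplement, so $P$ is normal. Thus $N$ is pronilpotent. If $N\neq1$, then $N_1=\overline{[N,N]N^p}$ is a proper subgroup for some $p$. By \eqref{duality}, $E/N_1\to G$ splits. The preimage of a complement is a proper supplement, a contradiction.
\end{proof}

By Shapiro's lemma, subgroups of flat groups are flat. Since $H_2(\Zz/p,\Fp)\neq0$, flat groups are torsion-free. We need the following case of Dunwoody's theorem \cite{Dun}, combined with the projectivity of finitely presented flat modules.

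\begin{fact}\label{dunwoody}
If $H$ is torsion-free and, for some field $k$, the augmentation ideal of $k[H]$ is flat and finitely presented, then $H$ is free.
\end{fact}

\begin{prop}\label{free}
A flat group $H$ which is finitely presented, or finitely generated and linear, is free.
\end{prop}

\begin{proof}
The first case is immediate from Fact \ref{dunwoody}. A finitely generated linear group has a residually $p$ subgroup of finite index for some $p$ \cite[Chapter 4]{Weh}, and a finitely generated torsion-free virtually free group is free \cite{Sta}. So we may assume that $H$ is residually $p$. Then the augmentation ideal $I$ of $\Lambda=\Fp[H]$ satisfies $\bigcap_kI^k=0$.

Let $Z$ be the kernel of a surjection $\Lambda^d\to I$. Flatness gives $Z\cap I\Lambda^d=IZ$, so $Z=Z_0+IZ$ for a finitely generated submodule $Z_0$. It also gives a homomorphism $\beta\colon\Lambda^d\to Z$ which is the identity on $Z_0$ (see \cite[\S4]{Lam} for both properties). For every $k$ we have $Z=Z_0+I^kZ$, hence $(1-\beta)Z\subseteq I^k\Lambda^d$. Thus $\beta$ is a retraction onto $Z$, and $I$ is finitely presented.
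\end{proof}

\section{Galois theory of existentially closed actions}
In this section $T$ need not be stable. Besides quantifier elimination and coding of finite sets, we assume only that \textbf{there is an infinite indiscernible set of finite tuples}. This holds in every stable theory, and also in algebraically closed valued fields.

\subsection{A model companion has few finite extensions}
For a definably closed $G$-structure $B$ let
$$E_B=\{(e,g)\in\aut(\acl(B))\times G\;:\;e|_B=\sigma_g\}.$$
This is a profinite extension of $G$ with kernel $\gal(B)$.

\begin{lemma}\label{frattini}
If $B$ is e.c., then $E_B$ has no proper supplement, and $\gal(B)$ has at most $2^{|G|+\aleph_0}$ open subgroups.
\end{lemma}

\begin{proof}
If $E_0$ is a supplement with kernel $N_0$, then $G=E_0/N_0$ acts on $\acl(B)^{N_0}$, extending the action on $B$. So $\acl(B)^{N_0}=B$. Therefore $N_0=\gal(B)$ and $E_0=E_B$.

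Let $\Delta\leqslant E_B$ be generated by one lift of each element of $G$, and let $N_0$ be the closure of $\Delta\cap\gal(B)$. Then $\Delta N_0$ is a supplement with kernel $N_0$. Hence $\gal(B)$ has a dense subgroup of size at most $|G|+\aleph_0$. An open subgroup is determined by its intersection with a dense one.
\end{proof}

\begin{prop}\label{bounded}
Assume that $T_G^{\mc}$ exists and $B\models T_G^{\mc}$. Fix $n$ and a finite tuple of sorts. There are only finitely many sets $\dcl(Ba)$, where $a$ is a tuple of these sorts with at most $n$ conjugates over $B$.
\end{prop}

\begin{proof}
Take $M\models T$ containing $B$, and expand it by a predicate for $B$ and by the action on $B$. By Fact \ref{codes}, the set of these tuples $a$ is definable. For two of them, $a'\in\dcl(Ba)$ if and only if some $B$-definable set of at most $n^2$ pairs contains $(a,a')$ and no other pair with first coordinate $a$. So the equivalence relation $\dcl(Ba)=\dcl(Ba')$ is definable too.

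In any elementary extension $(M^*,B^*)$, the structure $B^*$ is e.c., and the same formulas have the same meaning. If there were infinitely many classes, there would be more than $2^{|G|+\aleph_0}$ in some such extension. They would give distinct open subgroups of $\gal(B^*)$, against Lemma \ref{frattini}.
\end{proof}

\subsection{Group extensions inside an indiscernible set}
\begin{prop}\label{realize}
Assume that $T_G^{\mc}$ exists. Then every profinite extension $E$ of $G$ with elementary abelian pro-$p$ kernel $N$ has a supplement with finite kernel.
\end{prop}

\begin{proof}
Let $\mathcal{U}$ be the set of open subgroups of index $p$ in $N$, and let
$$\Omega=\coprod_{U\in\mathcal{U}}E/U.$$
The stabilizer in $N$ of the point $eU$ is $eUe^{-1}\in\mathcal{U}$. So $N$ acts on $\Omega$ continuously and faithfully, with orbits of size $p$.

Take an indiscernible set $(a_x)_{x\in\Omega}$ of distinct tuples. Every permutation of it is elementary, so $E$ acts on $D=\dcl(a_x:x\in\Omega)$. The set of invariants $A=D^N$ is then a $G$-structure.

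For a finite tuple $d$ from $D$, the code of the finite set $N\cdot d$ lies in $D$ and is fixed by $N$, so it lies in $A$. Thus $D\subseteq\acl(A)$, and every $f\in\aut(\DD/A)$ satisfies $f(d)\in N\cdot d$ for all $d$. By compactness of $N$,
\begin{equation}\label{galoisN}
\text{every $f\in\aut(\DD/A)$ agrees on $D$ with a unique element of $N$.}
\end{equation}

Extend $A$ to an e.c.\ $G$-structure $B\subseteq\DD$. Let $(e,g)\in E_B$, and let $\tilde g\in E$ lift $g$. The elementary maps $e$ and $\tilde g$ agree on $A$. By \eqref{galoisN} there is a unique $\rho(e,g)\in E$ above $g$ which agrees with $e$ on $D$. The map $\rho\colon E_B\to E$ is a homomorphism over $G$, and it is continuous on $\gal(B)$. Hence its image is a supplement with kernel $N_0=\rho(\gal(B))$.

Regard $U\in\mathcal{U}$ as a point of $\Omega$. The tuple $a_U$ has at most $p$ conjugates over $B$, and its stabilizer in $\gal(B)$ is $\rho^{-1}(U)$. All these tuples have the same sorts. By Proposition \ref{bounded}, there are only finitely many subgroups $N_0\cap U$. They have finite index in $N_0$ and trivial intersection, so $N_0$ is finite.
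\end{proof}

The relations which cut out $N$ may be coded in infinitely many different sorts of $A$. This does no harm, because Proposition \ref{bounded} is applied only to the tuples $a_U$.

\subsection{From Galois groups to the group $G$}
The theory $T$ no longer appears in the conclusion of Proposition \ref{realize}. It remains to see what this conclusion says about $G$.

\begin{lemma}\label{hide}
Assume that $G$ is not locally finite. Every $\Fp[G]$-module $V$ embeds into an $\Fp[G]$-module $W$ such that
\begin{enumerate}
\item $H_2(G,V)\to H_2(G,W)$ is injective,
\item every homomorphism from $W$ to a finite $\Fp[G]$-module vanishes on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda=\Fp[G]$ and fix an infinite finitely generated $S\leqslant G$. Choose a finite generating set $\Sigma_H$ for each subgroup $H$ of finite index in $S$. To obtain $W$, for every pair $(v,H)$ with $v\in V$ we adjoin new generators $u_{v,H,s}$, $s\in\Sigma_H$, and the relation
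$$v=\sum_{s\in\Sigma_H}(s-1)u_{v,H,s}.$$

The map $\Lambda\to\Lambda^{\Sigma_H}$, $\lambda\mapsto(\lambda(s-1))_s$, is injective. Indeed, an element of its kernel has finite support and is invariant under the infinite group $H$. It follows that $V$ embeds into $W$ and that $W/V$ has a free resolution of length one. So $H_3(G,W/V)=0$, which gives (1).

On any finite module, some subgroup $H$ of finite index in $S$ acts trivially. The relations for this $H$ give (2).
\end{proof}

\begin{theorem}\label{obstruction}
If $T_G^{\mc}$ exists, then $G$ is flat, or $G$ is locally finite and satisfies $\mathsf{B}(G)$.
\end{theorem}

\begin{proof}
Suppose first that $G$ is not locally finite and that $0\neq z\in H_2(G,V)$ for an $\Fp[G]$-module $V$. Take $W$ from Lemma \ref{hide}. By \eqref{duality}, some $\omega\in H^2(G,W^\vee)$ is non-zero on the image of $z$. By Proposition \ref{realize}, $\omega$ comes from a finite submodule of $W^\vee$, which is the dual of a finite quotient $W_0$ of $W$. So $\omega$ factors through $H_2(G,W_0)$. But $V\to W_0$ is zero, so $\omega$ vanishes on the image of $z$, a contradiction.

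Now suppose that $\mathsf{B}(G)$ fails at $p$. Then there are finite subgroups $H_k\leqslant G$ such that the maximal elementary abelian $p$-quotients $A_k$ of $\mathcal{K}_{H_k}$ have unbounded size. The corresponding extension of $H_k$ by $A_k$ is a Frattini cover. Hence its class $\omega_k$ comes from no proper submodule of $A_k$.

Put $N=\prod_k\coind_{H_k}^GA_k$. By Shapiro's lemma there is $\omega\in H^2(G,N)$ which gives $\omega_k$, for every $k$, after restricting to $H_k$ and applying the projection $N\to A_k$. By Proposition \ref{realize}, $\omega$ comes from a finite submodule $N_0$. Then $N_0$ maps onto every $A_k$, which is impossible.
\end{proof}

\begin{cor}
If $G$ has an infinite finitely presented subgroup which is not free, then $T_G^{\mc}$ does not exist.
\end{cor}

\begin{proof}
Such a group is not locally finite, and it is not flat by Proposition \ref{free}.
\end{proof}

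\section{If the group is flat}
From now on \textbf{$T$ is stable}.

\subsection{The converse}
\begin{lemma}\label{models}
Let $G$ be flat.
\begin{enumerate}
\item Every e.c.\ $G$-structure is a model of $T$.
\item Let $T$ be obtained from a model complete theory $T_0$ by adding imaginaries and naming the definable relations. Then the e.c.\ $G$-structures are exactly the structures $M^{\eq}$, where $M$ is e.c.\ among the models of $T_0$ with a $G$-action.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be e.c. By Proposition \ref{split} and Lemma \ref{frattini}, $\gal(B)=1$, so $B=\acl(B)$. By Lemma \ref{induce} for $H=1$, $B$ is existentially closed in a model of $T$. Quantifier elimination makes it an elementary substructure.

By (1), it suffices in (2) to consider extensions of the form $M^{\eq}$. A structure is e.c.\ if and only if each of its extensions embeds over it into an elementary extension. Embeddings between models of $T_0$ are elementary, so this condition holds for $M$ exactly when it holds for $M^{\eq}$.
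\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Theorem \ref{obstruction} gives (1)$\Rightarrow$(2). If $G$ is flat, let $T_0$ be the theory of an infinite set. The e.c.\ $G$-sets form an elementary class \cite[Example 2.8]{Hof}, so Lemma \ref{models}(2) applies. If $G$ is locally finite and satisfies $\mathsf{B}(G)$, then $G$-fields of characteristic zero have a model companion \cite[Theorem C]{Yan}, and we take $T=\mathrm{ACF}_0$.
\end{proof}

\subsection{In the presence of a field}\label{sub:fields}
\begin{theorem}\label{fields}
Assume that $T$ interprets an infinite field $K$ which is algebraically closed or has positive characteristic. If $T_G^{\mc}$ exists and $G$ is not locally finite, then $G$ is locally free.
\end{theorem}

For the rest of this subsection we keep these assumptions. By Theorem \ref{obstruction}, $G$ is flat. Fix a finitely generated $H\leqslant G$ and a model $M_0$ over which $K$ is defined. All structures below contain $M_0$ with the trivial action.

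In characteristic $p>0$ put $k=\Fp$ and $A=(K,+)$. In characteristic zero put $k=\Zz$ and $A=K^\times$. In both cases $A$ is a connected stable group \cite{Po2} and an injective $k$-module. Let $\Lambda=k[H]$. Torsion always means $k$-torsion, so there is none if $k=\Fp$.

\begin{lemma}\label{generic}
Let $B$ be an $H$-structure which is a model of $T$. Let $U\subseteq W$ be $\Lambda$-modules with $W/U$ torsion-free. Every $\Lambda$-homomorphism $\chi\colon U\to A(B)$ extends to a $\Lambda$-homomorphism $\tilde\chi\colon W\to A(C)$, for some $H$-structure $C\supseteq B$, such that $\tilde\chi(w)\notin A(B)$ for $w\notin U$.
\end{lemma}

\begin{proof}
Call a $k$-linear map $\xi\colon W/U\to A(\DD)$ \emph{generic} if it sends every linearly independent $m$-tuple to a generic point of $A^m$ over $B$. The generic type of $A^m$ is unique. It is preserved by non-singular matrices over $k$, since they act surjectively. So generic maps exist on finitely generated $k$-submodules, and on $W/U$ by compactness. All generic maps have the same type over $B$. Adding a $k$-linear map with values in $A(B)$ preserves genericity.

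Extend $\chi$ to a $k$-linear map $\chi_0\colon W\to A(B)$ and put $\tilde\chi=\chi_0+\xi$ with $\xi$ generic. Let $h\in H$, and let $f\in\aut(\DD)$ extend $\sigma_h$. Both
$$f\tilde\chi-\sigma_h\chi_0=f\xi\qquad\text{and}\qquad\tilde\chi h-\sigma_h\chi_0=\xi h+(\chi_0h-\sigma_h\chi_0)$$
are generic maps on $W/U$. Hence $\sigma_h$ together with $\tilde\chi(w)\mapsto\tilde\chi(hw)$ is elementary. This defines the action on $C=\dcl(B\cup\tilde\chi(W))$.
\end{proof}

\begin{lemma}\label{uniform}
Let $P$ and $W$ be finitely generated free $\Lambda$-modules, let $U\subseteq W$ with $W/U$ torsion-free, and let $\alpha\colon P\to U$ be a homomorphism. Then $\alpha$ factors as $P\to P'\to U$, with $P'$ finitely presented, so that the following holds. For every $H$-structure $C$ and every $\Lambda$-homomorphism $P'\to A(C)$, the induced map on $P$ factors through $\alpha$ in some $H$-extension of $C$. If $\alpha$ is onto, we can take $P'$ to be a quotient of $P$.
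\end{lemma}

\begin{proof}
Write $U$ as a directed colimit of finitely presented modules $P_i$, with compatible maps $P\to P_i$ lifting $\alpha$. If $\alpha$ is onto, use quotients of $P$. A homomorphism $b\colon P\to A$ is given by a finite tuple. There are existential formulas $\psi_i(b)$ and $\varphi(b)$ saying that $b$ factors through $P_i$ and through $W$, respectively.

Suppose that all $\psi_i(b)$ hold in a sufficiently saturated model $B$ of $T_G^{\mc}$. Then $b$ factors through $U$. By Lemmas \ref{generic} and \ref{induce}, $\varphi(b)$ holds in a $G$-extension of $B$, hence in $B$. By compactness, a single $\psi_i$ implies $\varphi$ modulo $T_G^{\mc}$ and the diagram of $M_0$. Take $P'=P_i$. By Lemma \ref{induce} over $M_0$, every $C$ embeds into a model of this theory, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Apply Lemma \ref{uniform} to a surjection $\alpha$ onto the augmentation ideal $I\subseteq\Lambda$. By Lemma \ref{generic}, some homomorphism $P'\to A(C)$ has exactly the torsion of $P'$ as its kernel. It must kill the image of $\ker\alpha$. So the kernel of $P'\to I$ is torsion. If $k=\Fp$, then $I$ is finitely presented, and $H$ is free by Fact \ref{dunwoody}.

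Let $k=\Zz$. We have shown that $I\otimes\Qq$ is finitely presented over $\Qq[H]$. By Fact \ref{dunwoody}, it remains to prove that $H_2(H,V)=0$ for every finitely presented $\Qq[H]$-module $V$. Write $V=(W/U)\otimes\Qq$, with $\alpha\colon P\to U\subseteq W$ as in Lemma \ref{uniform} and $U/\alpha(P)$ torsion. Let $P'$ be given by that lemma. Let $\mu\cong\Qq/\Zz$ be the torsion subgroup of $A$, on which $H$ acts trivially.

\medskip\noindent
\textbf{Claim:} The map $\Ext^1_\Lambda(U,\mu)\to\Ext^1_\Lambda(P',\mu)$ is injective.

\noindent
Proof of the claim: Let $0\to\mu\to\tilde U\xrightarrow{\pi}U\to0$ be an extension such that $P'\to U$ has a lift $\ell\colon P'\to\tilde U$. Lemma \ref{generic} gives $\iota\colon\tilde U\to A(C)$ which is the identity on $\mu$. After extending $C$, there is $b\colon U\to A(C)$ such that $b\alpha$ equals the map induced by $\iota\ell$ on $P$. So $\iota-b\pi$ kills the image of $P$ in $\tilde U$. The quotient of $\tilde U$ by this image is torsion, hence $\iota-b\pi$ takes values in $\mu$. It is a retraction onto $\mu$, and the extension splits. This proves the claim.

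\medskip
Since $\Ext^1_\Lambda(-,\Qq/\Zz)=\Hom(H_1(H,-),\Qq/\Zz)$, the claim says that $H_1(H,P')$ maps onto $H_1(H,U)\cong H_2(H,W/U)$. The first group is finitely generated, because $P'$ is finitely presented. The last one is divisible, because $W/U$ is torsion-free and $H_2(H,(W/U)\otimes\Fp)=0$ for every $p$. So $H_2(H,W/U)=0$, and $H_2(H,V)=0$.
\end{proof}

\subsection{How many automorphisms can be generic?}
Let $F_n$ be the free group of rank $n$, and define
$$r(T)=\sup\{n<\omega\;:\;T_{F_n}^{\mc}\text{ exists}\}.$$

\begin{prop}\label{rank}
The theory $T_{F_n}^{\mc}$ exists for every finite $n\leqslant r(T)$. If $r(T)\geqslant2$ and $\acl(\emptyset)=\dcl(\emptyset)$, then $r(T)=\infty$.
\end{prop}

\begin{proof}
Suppose that $F$ is free, $T_F^{\mc}$ exists and $H\leqslant F$. By Lemmas \ref{models} and \ref{induce}, the models of $T_F^{\mc}$ are e.c.\ as $H$-structures. By Fact \ref{criterion}, $T_H^{\mc}$ exists as soon as every $H$-structure embeds into an $F$-structure.

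This is clear if $H$ is a free factor of $F$. If $\acl(\emptyset)=\dcl(\emptyset)$, it holds for all $H$, by Lemma \ref{induce} over $\dcl(\emptyset)$. Finally, $F_2$ contains every $F_n$.
\end{proof}

\begin{prop}\label{infinity}
If $r(T)=\infty$, then $T_G^{\mc}$ exists for every locally free and every finite group $G$.
\end{prop}

\begin{proof}
Let $G$ be locally free. By Lemmas \ref{models} and \ref{induce}, a $G$-structure is e.c.\ if and only if it is e.c.\ for every finitely generated subgroup. This is an elementary condition.

Let $G=F/R$ be finite, with $F$ free of finite rank. Then $R$ is finitely generated. Consider the pairs $(M,B)$ such that $M\models T_F^{\mc}$ and
\begin{enumerate}
\item[(i)] $B$ is a definably closed $G$-substructure of $M^R$, existentially closed in $M^R$,
\item[(ii)] $B$ has no proper $G$-extension inside $\acl(B)$.
\end{enumerate}
Condition (ii) fails exactly when there is a finite minimal $B$-definable set $X$ of tuples $(x_g)_{g\in G}$ such that $|X|>1$ and
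$$\tau(X)=\{(x_{\tau g})_{g\in G}\;:\;(x_g)_{g\in G}\in X\}$$
for each generator $\tau$ of $F$. Indeed, for a tuple in $X$, this equality says that $\tau|_B$ together with $x_g\mapsto x_{\tau g}$ is elementary. By Fact \ref{codes}, the pairs form an elementary class. Every e.c.\ $G$-structure occurs as such a $B$. By Fact \ref{criterion}, it remains to show that each such $B$ is e.c.

Let $C$ be a definably closed $G$-extension of $B$. By (ii), $C\cap\acl(B)=B$, so the type of $C$ over $B$ is stationary \cite[Section 3.4]{Hof}. Move $C$ to be independent from $M$ over $B$. Then the actions of $F$ on $C$ and on $M$ combine to an action by elementary maps. A quantifier-free formula over $B$ with a solution in $C$ thus has an $R$-invariant solution in an extension of $M$. Hence it has a solution in $M^R$, and by (i) in $B$.
\end{proof}

\begin{prop}\label{examples}
For every $r<\omega$ there is an $\omega$-stable theory $T$ with $r(T)=r$.
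\end{prop}

\begin{proof}
Let $Q=(\Zz/2)^{r+1}$, and let $Y$ be the disjoint union of the sets $Q/Q'$ over all subgroups $Q'$ of index two. The group $Q$ acts faithfully on $Y$ with no fixed point, while every proper subgroup has a fixed point.

The theory $T_0$ has three sorts. The first is $Y$ with all $Q$-invariant relations, so its automorphism group is $Q$. The second is a set $J$ with distinct constants $c_k$, $k<\omega$. The third is a set $X$ with a map $\pi\colon X\to J$ all of whose fibres are infinite. For each $k$ there is also a relation which is the graph of a map $\lambda_k\colon\pi^{-1}(c_k)\to Y$, again with all fibres infinite. A back-and-forth argument shows that $T_0$ is complete, model complete and $\omega$-stable. Let $T$ be as in Lemma \ref{models}(2). By that lemma we may work with actions on models of $T_0$.

Let $n>r$. Take an e.c.\ model in which $F_n$ acts on $Y$ through all of $Q$. No fibre $\pi^{-1}(c_k)$ contains an $F_n$-fixed point. By compactness, some elementary extension has a fixed point $b\in J$, different from all $c_k$, whose fibre contains no fixed point. We can add one to this fibre, so the extension is not e.c. Hence $T_{F_n}^{\mc}$ does not exist.

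Let $n\leqslant r$. For finite $P,P'\subseteq F_n$ with $P'\cap\langle P\rangle=\emptyset$, call a point \emph{suitable} if it is fixed by $P$ and moved by each element of $P'$. Consider the axioms which say, for all such $P$ and $P'$, that there are infinitely many suitable points
\begin{enumerate}
\item[(a)] in $J$,
\item[(b)] in $\lambda_k^{-1}(y)$, for each $k$ and each $P$-fixed $y\in Y$,
\item[(c)] in $\pi^{-1}(j)$, for each $P$-fixed $j\in J$.
\end{enumerate}
An e.c.\ model satisfies them, because we can add orbits of the form $F_n/\langle P\rangle$. For (c) with $j=c_k$ this needs a $P$-fixed point of $Y$. There is one, since the image of $F_n$ in $Q$ is a proper subgroup.

Conversely, let $M$ satisfy the axioms, let $M'$ extend $M$, and let $M^*\succ M$ be $|M'|^+$-saturated. For every $H\leqslant F_n$, each $H$-invariant set of the kinds listed in (a)--(c) has in $M^*$ more than $|M'|$ points with stabilizer exactly $H$. So we can embed $M'$ into $M^*$ over $M$, one orbit at a time, first on $J$ and then on $X$. Thus $M$ is e.c., and $T_{F_n}^{\mc}$ exists.
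\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Let $G$ be infinite and finitely generated, and suppose that $T_G^{\mc}$ exists. Then $G$ is flat by Theorem \ref{obstruction}. It is free by Proposition \ref{free} in case (1), and by Theorem \ref{fields} in case (2). Proposition \ref{rank} completes both parts, and with Proposition \ref{infinity} it gives (3). The finite values of $r(T)$ come from Proposition \ref{examples}. The infinite set has $r(T)=\infty$, by the proof of Theorem \ref{mainA}.
\end{proof}

\section{Postlude}
Comparing Theorem \ref{mainA} with Yanagawa's list for fields leaves one question, and it belongs to group theory.

\begin{question}\label{qflat}
Is every flat group locally free? Equivalently, is a finitely generated group free if all its profinite extensions split?
\end{question}

This is a version, with finite coefficients, of the classical question about groups of homological dimension one. A positive answer would remove the extra hypotheses from Theorem \ref{mainB}(1) and (2), leaving only that $G$ is infinite and finitely generated. A negative answer would give a group which acts generically on the infinite set with its imaginaries, but not on fields. So those hypotheses cannot be removed without answering Question \ref{qflat}.

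For infinite locally finite groups, Theorem \ref{mainA} tells which ones occur for some theory. We have not determined how this depends on the theory.

\begin{question}
For which stable theories $T$ does $T_G^{\mc}$ exist for all locally finite groups satisfying $\mathsf{B}(G)$?
\end{question}

\end{document}
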